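\documentclass{amsart}

\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\scH}{\mathscr{H}}
\newcommand{\scK}{\mathscr{K}}
\newcommand{\scO}{\mathscr{O}}
\newcommand{\scP}{\mathscr{P}}
\newcommand{\scR}{\mathscr{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Bl}{Bl}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
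\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title[Castelnuovo--de Franchis inequalities]{Optimal Castelnuovo--de Franchis inequalities in degrees two and three in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound from below the rank of cup products on the first $\ell$-adic cohomology of a smooth projective variety, in any characteristic. If there is no pencil of genus greater than $b_1/4$, products of two classes span a space of dimension at least $b_1^{3/2}-O(b_1)$. Under an analogous hypothesis, and if the Albanese morphism is finite, products of three classes span a space of dimension at least $b_1^2/45$. In every positive characteristic the first bound is asymptotically exact, and the second has the correct order of growth.
\end{abstract}

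\maketitle

\section{Introduction}

\subsection{}

Let $X$ be a smooth projective variety over an algebraically closed field, with Albanese variety of dimension $q$, so that $b_1(X)=2q$. Denote by $\rho_d(X)$ the rank of the cup product
\[
\textstyle\bigwedge^d \rH^1(X,\Q_\ell) \to \rH^d(X,\Q_\ell).
\]
Classes pulled back from a curve have very few independent products. A problem going back to Castelnuovo and de Franchis asks how large these ranks must be when fibrations of this kind are ruled out. In this paper we determine, in positive characteristic, the asymptotic answer for $\rho_2$ and the order of growth for $\rho_3$.

\subsection{Complex varieties}

The classical inequality says that a complex surface with no pencil of genus at least $2$ satisfies $p_g \geq 2q-3$. See~\cite{mlp} for a survey of the question of its sharpness, and~\cite{duling} for the recent proof that equality is impossible for surfaces of general type with $q \geq 6$. There are versions for K\"ahler groups~\cite{abckt}, for classes of type $(1,1)$~\cite{cp}, and in higher dimension~\cite{pp,lp,ga}. For varieties of a fixed dimension, the bounds in these works are linear in $q$. Their proofs rest on Hodge theory, and do not carry over to positive characteristic.

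\subsection{Arbitrary characteristic}

Our results, for $q>0$, are as follows.
\begin{itemize}
\item If $X$ has no pencil of genus greater than $q/2$, then
\[
\rho_2(X) \geq 1+\tfrac12 (b_1+1)\bigl(\sqrt{4b_1+9}-3\bigr).
\]
\item Suppose that the Albanese morphism is finite, and that the image of $X$ in any $q'$-dimensional quotient of the Albanese variety has dimension at least $3q'/q$. Then
\[
\rho_3(X) \geq b_1^2/45.
\]
\item In every positive characteristic there are surfaces as in the first statement with $b_2 \sim b_1^{3/2}$, and threefolds as in the second with $b_3 \sim b_1^2$, where $b_1 \to \infty$.
\end{itemize}
No condition is imposed on the isogeny type of the Albanese variety. The precise statements are Theorems~\ref{thm:main} and~\ref{thm:examples}. The examples are Fano schemes of Hermitian hypersurfaces, whose Betti numbers were computed by Cheng~\cite{cheng1,cheng2}.

\subsection{Positivity}

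In~\S\ref{ss:balanced} we find a polarization for which the cup product is almost as symmetric as possible. This is a minimization argument of the type of Kempf--Ness~\cite{kn} and of Gurvits' operator scaling~\cite{gurvits}. We then encode the cup product by Hermitian matrices. Its antisymmetry lets us evaluate certain sums of squares, and the bounds express the nonnegativity of these sums. This step is analogous to the Krein conditions for association schemes~\cite[\S 2.3]{bcn}.

To obtain Hermitian matrices from $\ell$-adic data, we need to know the sign of the square of a primitive algebraic class on certain products of linear sections of $X$. This is the non-strict part of Grothendieck's standard conjecture of Hodge type. That conjecture is classical for surfaces. For abelian varieties see~\cite{milne,ancona} and the preprint~\cite{openai}, and for Hermitian hypersurfaces see~\cite{harashita}. These cases do not cover the products we need, so Section~\ref{sec:sign} contains a proof of the required inequality, which does not depend on them. It combines the device of Bloch--Gieseker~\cite{bg} for extracting a sign from the hard Lefschetz theorem with an amplification by fibre powers of a family with large monodromy, as in~\cite{weil1}. Nearby cycles control these fibre powers at the singular fibres.

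\subsection{Further comments}

Our examples carry pencils of small genus. They therefore do not decide whether the bounds can be improved when \emph{all} pencils of genus at least $2$ are excluded. We claim no optimality in characteristic $0$, nor for the constant $45$.

We obtain no bound specific to $\rho_d$ for $d \geq 4$. The method uses the algebraicity of the projection onto primitive cohomology in degree $d$, which is available in general only for $d \leq 3$. Finally, nothing here bears on the strict positivity predicted by the standard conjecture.

\section{Preliminaries}

\subsection{Conventions}
\label{ss:conventions}

We fix an algebraically closed field $\F$ and a prime $\ell$ invertible in $\F$. Varieties are integral, cohomology has coefficients in $\Q_\ell$, and Tate twists are trivialized. A class is \emph{algebraic} if it is a $\Q$-linear combination of cycle classes. A \emph{pencil of genus $g$} is a surjective morphism onto a smooth projective curve of genus $g$. We use the Lefschetz theorems~\cite{weil2} freely.

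Over $\overline{\F}_p$ we also use the following form of hard Lefschetz~\cite[Th\'eor\`eme~5.4.10]{bbd}.
\begin{itemize}
\item[(HL)] If $\mathscr{F}$ is a pure perverse sheaf on a projective variety and $L$ is an ample $\Q$-class, then $L^i : \rH^{-i}(\mathscr{F}) \to \rH^i(\mathscr{F})$ is an isomorphism for all $i \geq 0$.
\end{itemize}
A proper morphism $f$ from a smooth variety $Y$ is \emph{semismall} if $\dim S - \dim f(S) \leq \operatorname{codim} S$ for every subvariety $S \subset Y$. In this case $f_*\Q_\ell[\dim Y]$ is perverse. By the decomposition theorem, the intersection form on the components of dimension $\frac12\dim Y$ of a fibre is then nondegenerate; see~\cite{dcm}.

\subsection{Semistability}

Let $X$ be a smooth projective variety with Albanese morphism $a : X \to A$. We assume that $q=\dim A$ is positive, and set
\[
V=\rH^1(X)=\rH^1(A), \qquad n=\dim V=2q.
\]

\begin{defn}
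Let $d \geq 2$. We say that $X$ is \emph{$d$-semistable} if, for every surjective homomorphism of abelian varieties $A \to A'$, the image of $X$ in $A'$ has dimension at least $d \cdot \dim(A')/q$.
\end{defn}

\begin{rmk}
\label{rmk:semistable}
(1) The image of $X$ in $A'$ generates $A'$. Hence $X$ is $2$-semistable if and only if it has no pencil of genus greater than $q/2$.

(2) If $X$ is $d$-semistable then $\dim X \geq d$. Let $X' \subset X$ be a smooth $d$-dimensional complete intersection of very ample divisors. Its Albanese variety is isogenous to $A$. If the image of $X$ in $A'$ has dimension $e$, that of $X'$ has dimension $\min(d,e)$. So $X'$ is $d$-semistable, and $\rho_d(X) \geq \rho_d(X')$.
\end{rmk}

\subsection{Operators attached to a polarization}
\label{ss:operators}

Assume that $\dim X=d \geq 2$, and let $H$ be a nef $\Q$-class with $H^d>0$. We normalize $\int : \rH^{2d}(X) \to \Q_\ell$ by $\int H^d=1$, and put
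\[
\psi(b,c)=\textstyle\int bc\,H^{d-1} \qquad (b,c \in V).
\]
To $\eta \in \bigwedge^2 V=\rH^2(A)$ we attach $U_\eta \in \End(V)$ by the linear rule
\[
U_{c \wedge b}=\tfrac12\bigl(b\,\psi(c,-)-c\,\psi(b,-)\bigr), \qquad\text{so that}\qquad \tr U_\eta=\textstyle\int a^*\eta\, H^{d-1}.
\]
The form $\psi$ is nondegenerate if $H$ is ample. Whenever it is nondegenerate, we define a linear map $U \mapsto \hat U$ from $\End(V)$ to $\bigwedge^2 V$ by sending $b\,\psi(c,-)$ to $c \wedge b$. On $\psi$-self-adjoint operators it is inverse to $\eta \mapsto U_\eta$.

Let $\theta$ be an ample $\Q$-class on $A$, and view elements of $\bigwedge^2 V$ as maps $V^* \to V$. Then $\eta \mapsto \eta\theta^{-1}$ identifies $\NS(A)_\Q$ with the Rosati-symmetric elements of $\End(A)_\Q$, on which $\tr(Y^2)$ is positive definite~\cite[\S\S 20--21]{mumford}. We have $U_\eta=(\eta\theta^{-1})U_\theta$. Moreover $U_\theta$ is itself such a symmetric element. Indeed, $H^{d-1}$ is a $\Q$-combination of classes of smooth curves $C$, and the form defined by $C$ comes from the symmetric homomorphism $A^\vee \to \mathrm{Jac}(C) \to A$. For the same reason, when $\psi$ is nondegenerate its inverse $\psi^{-1} \in V \otimes V \subset \rH^2(X \times X)$ is algebraic.

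\subsection{Almost balanced polarizations}
\label{ss:balanced}

\begin{lem}
\label{lem:balanced}
Assume that $X$ is $d$-semistable of dimension $d$. There is a sequence of ample $\Q$-classes $\theta$ on $A$ such that, for $H=a^*\theta$, the form $\psi$ is nondegenerate and
\[
\tr\bigl((nU_\theta-1)^2\bigr) \to 0, \qquad \textstyle\int (a^*\hat 1)^2H^{d-2} \to n^2.
\]
\end{lem}

\begin{proof}
The form $\mathfrak{q}(\theta)=(a^*\theta)^d$ on $\NS(A)_\Q$ is positive on the ample cone, since $\dim a(X)=d$. On the real ample cone consider the scale-invariant function
\[
\varphi(\theta)=\tfrac1d\log \mathfrak{q}(\theta)-\tfrac1q\log(\theta^q).
\]
We claim that $\varphi$ is bounded below. Let $\mathbf{G}$ be the reductive $\Q$-group of elements of $\End(A)_\Q$ with determinant $1$ on $V$. Then $\mathbf{G}(\R)$ acts transitively on ample classes of a given volume. If the claim fails, there are $g_j \in \mathbf{G}(\R)$ with $\mathfrak{q}(g_j^*\theta) \to 0$ for one ample $\theta$, and hence, by monotonicity of intersection numbers, for all of them. So $0$ lies in the closure of the orbit of $\mathfrak{q}$.

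By~\cite{kempf}, some cocharacter of $\mathbf{G}$ defined over $\Q$ contracts $\mathfrak{q}$ to $0$. It determines an isogeny $A \to A_1 \times \cdots \times A_r$ and weights $w_1<\dots<w_r$ with $\sum w_iq_i=0$, where $q_i=\dim A_i$. Let $\theta_i$ be the pullback to $X$ of an ample class on $A_i$. Then $\prod \theta_i^{e_i} \neq 0$ and $\sum e_i=d$ imply $\sum e_iw_i>0$.

Let $d_j$ be the dimension of the image of $X$ in $A_1 \times \cdots \times A_j$, and take $e_j=d_j-d_{j-1}$. Cutting successively by general divisors from $A_1, A_2, \dots$ shows that $\prod\theta_j^{e_j}>0$. But $d_j \geq \frac dq(q_1+\dots+q_j)$, so
\[
\sum_j e_jw_j=dw_r-\sum_{j<r}d_j(w_{j+1}-w_j) \leq \frac dq\sum_j q_jw_j=0.
\]
This contradiction proves the claim.

The Riemannian metric $\|\eta\|^2=\tr((\eta\theta^{-1})^2)$ on the ample cone is homogeneous, hence complete. A smooth function bounded below on a complete manifold has arbitrarily small gradient. Here
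\[
d\varphi(\eta)=\tr\bigl(\eta\theta^{-1}(U_\theta-1/n)\bigr), \qquad\text{so}\qquad \|d\varphi\|^2=\tr\bigl((U_\theta-1/n)^2\bigr).
\]
Since rational classes are dense, we get the first limit. The eigenvalues of $nU_\theta$ are real and tend to $1$, so $\psi$ is eventually nondegenerate. Finally $\hat 1\,\theta^{-1}=U_\theta^{-1}$. Thus for any $\epsilon>0$ the class $\hat 1$ eventually lies between $(n-\epsilon)\theta$ and $(n+\epsilon)\theta$ for the order defined by the ample cone, which gives the second limit.
\end{proof}

\section{The sign of a primitive algebraic class}
\label{sec:sign}

\subsection{Setting}

This section is devoted to the following statement, the only result from it that is used later.

\begin{thm}
\label{thm:sign}
Let $Y$ be a smooth projective variety of dimension $2m$, let $H$ be an ample class, and let $z \in \rH^{2m}(Y)$ be an algebraic class with $Hz=0$. Then $(-1)^m z^2 \geq 0$.
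\end{thm}

By spreading out and specializing, we may assume in this section that $\F=\overline{\F}_p$. We also assume that $m \geq 1$, that $z \neq 0$, and that $H$ is very ample.

\begin{lem}
\label{lem:smoothing}
There are smooth subvarieties $Z_1,Z_2 \subset Y$ of dimension $m$ whose classes form a basis of $\Q z \oplus \Q H^m$.
\end{lem}

\begin{proof}
For $Z_2$ take a general linear section. For $Z_1$ we follow Kleiman~\cite[\S 5]{kleiman}. Some $\xi \in K_0(Y)$ has Chern character a nonzero multiple of $z$. Every vector bundle is a quotient of a sum of copies of some $\scO(-t)$, so we can write $\xi=[E]-r[\scO(-t)]$ with $E$ a bundle of rank $r \geq m$. Since $Hz=0$, twisting does not change $\mathrm{ch}(\xi)$. Hence $c_m(E(t'))$ is a combination of $z$ and $H^m$ in which $z$ has a nonzero coefficient.

For $t' \gg 0$, let $Z_1$ be the locus where $r-m+1$ general sections of $E(t')$ are dependent. It represents this class, and it is smooth of dimension $m$ by \emph{loc.~cit.}, because the rank drops further only in codimension $2m+2$. Sections take independent values at any two points, so the fibre square of the universal family of such loci is irreducible off the diagonal. Since $m \geq 1$, it follows that $Z_1$ is irreducible.
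\end{proof}

We write $z=\lambda_1[Z_1]+\lambda_2[Z_2]$ with $\lambda_i \in \Q$.

\subsection{Contracting the cycles}
\label{ss:contract}

Let $s=2m+2$ and $\bP=\bP^s$, with hyperplane class $h$. Fix distinct points $p_1,p_2 \in \bP$, and let $\widetilde\bP$ be the blow-up of $\bP$ at these points. In $Y \times \bP$ put $\Sigma_i=Z_i \times \{p_i\}$, $\Sigma=\Sigma_1 \sqcup \Sigma_2$ and $D=H+h$.

\begin{lem}
\label{lem:contract}
For $e_1 \gg 0$, the intersection $W$ of $s-1$ general members of $|e_1D|$ containing $\Sigma$ is a smooth variety of dimension $2m+1$. The projection $f : W \to \bP$ satisfies $f^{-1}(p_i)=\Sigma_i$ as schemes, and $\Bl_\Sigma W \to \widetilde\bP$ is finite.
\end{lem}

\begin{proof}
Smoothness follows from~\cite{ak}, since at each step $2\dim\Sigma$ is smaller than the ambient dimension. On $\mathbb{B}=\Bl_\Sigma(Y \times \bP)$ our linear system has no base point, and it imposes independent conditions at any $s+1$ points with distinct images in $Y$.

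The strict transforms of the $Y \times \{p_i\}$ have dimension $2m$, so they miss the intersection of $2m+1$ general members. This gives $f^{-1}(p_i)=\Sigma_i$, and an embedding $\Bl_\Sigma W \subset Y \times \widetilde\bP$. Away from these strict transforms, $\mathbb{B}$ maps to $\widetilde\bP$ with fibres of dimension $2m$. The $(s+1)$-tuples in a common fibre with distinct images in $Y$ depend on $s+2m(s+1)$ parameters, and containing one is $(2m+1)(s+1)$ conditions. So no fibre of $\Bl_\Sigma W \to \widetilde\bP$ has more than $s$ points.
\end{proof}

Let $L=e_2D|_W$ with $e_2 \gg 0$. By~\cite{ak} again, there is a smooth $Y_0 \in |L|$ containing $\Sigma$. The restriction of $f$ to any smooth member of $|L|$ is semismall, so $h$ satisfies hard Lefschetz on that member.

Let $\sigma_i \in \rH^{2m}(Y_0)$ be the class of $\Sigma_i$. The conormal bundle of $\Sigma_i$ in $Y_0$ is globally generated, and $\sigma_i^2 \neq 0$ by~\S\ref{ss:conventions}. Therefore
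\begin{equation}
\label{eqn:sigma}
h\sigma_i=0, \qquad \sigma_1\sigma_2=0, \qquad (-1)^m\sigma_i^2>0.
\end{equation}

By the Lefschetz theorems, $\rH^*(W)$ is the direct sum of $\rH^*(Y \times \bP)/\mathrm{Ann}[W]$ and a subspace of degree $2m+1$ killed by $H$ and $h$. Choose a homogeneous basis of the primitive cohomology of $Y$ containing $1$ and $z$, and a basis of this last subspace. We obtain a $\Q$-form of the graded $\Q_\ell[H,h]$-module $\rH^*(W)$, in which
\[
\cT=\Q[H,h]\cdot 1+\Q[h]\cdot z
\]
is a direct summand. The elements of $\cT$ are algebraic. Pushing forward to $Y \times \bP$ shows that $\cT$ contains the classes of the $\Sigma_i$.

We have an orthogonal decomposition $\rH^{2m}(Y_0)=\rH^{2m}(W) \oplus \rH_{\mathrm{van}}$, whose first projection is the Gysin map followed by $L^{-1}$. Hence the first components of the $\sigma_i$ lie in $\cT$, and their second components have rational intersection numbers. Write
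\[
\lambda_1\sigma_1+\lambda_2\sigma_2=u+v, \qquad u \in \rH^{2m}(W), \quad v \in \rH_{\mathrm{van}}.
\]
The left-hand side pushes forward to $zh^s=zD^s$ in $Y \times \bP$. With $\delta=e_1^{s-1}e_2$ we deduce that $u=z/\delta$, and that on $Y_0$
\begin{equation}
\label{eqn:u}
u^2=z^2/\delta.
\end{equation}

\subsection{A locally acyclic family}
\label{ss:family}

For $e_2 \gg 0$ we have $N=\dim \rH_{\mathrm{van}}>8$. By a theorem of Deligne and Katz, the monodromy of the smooth members of $|L|$ is then Zariski dense in the orthogonal group of $\rH_{\mathrm{van}}$; see~\cite[\S 4.4]{weil2} and~\cite[\S 2.2]{katz}. The members having a singularity other than an ordinary quadratic point form a subset of codimension at least $2$~\cite[Exp.~XVII]{sga7}.

A general complete intersection curve of large degree through $[Y_0]$ avoids this subset. It also has the same monodromy group, by Bertini's irreducibility theorem applied to the finite Frattini quotient of that group. The fibres have even dimension. So, by the Picard--Lefschetz formula~\cite[Exp.~XV]{sga7}, the variation at each singular point vanishes on the kernel of a quadratic character of inertia.

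Passing to a finite cover of the curve, we obtain a smooth projective curve $C$, a point $c_0$, and a divisor $\cY \subset W \times C$ with projection $\pi : \cY \to C$, such that:
\begin{itemize}
\item the fibre over $c_0$ is $Y_0$, and $\pi$ is smooth outside a finite set of points;
\item the Zariski closure of the monodromy group on $\rH_{\mathrm{van}}$ contains $\mathrm{SO}_N$;
\item inertia acts trivially on the nearby cycles along every fibre.
\end{itemize}
Let $F$ be the class of a point of $C$. Then $[\cY]=L+eF$ for an integer $e$.

Let $\scK$ be the intersection complex of $\cY$, shifted so that it is $\Q_\ell$ on the smooth locus. The vanishing cycles of an intermediate extension with unipotent nearby cycles are the image of the logarithm of monodromy~\cite{beilinson}. Hence $\scK$ is universally locally acyclic (ULA) over $C$.

The complex $\scR=R\pi_*\scK$ is pure, so it is the sum of its shifted cohomology sheaves $\scR^i$, which are lisse. These sheaves are constant for $i \neq 2m$, and $\scR^{2m}=\rH^{2m}(W) \oplus \scH$ with $\scH$ absolutely irreducible of rank $N$. Put
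\[
\scP=\ker(h : \scR^{2m} \to \scR^{2m+2})=P_0 \oplus \scH, \qquad P_0 \subset \rH^{2m}(W).
\]

\begin{lem}
\label{lem:lift}
There are a morphism $\phi : \scP[-2m] \to \scR$ inducing the inclusion, and an endomorphism $\kappa=\kappa_0 \oplus \kappa_1$ of $\scP$, such that $h\phi=F\phi\kappa$ and:
\begin{enumerate}
\item $\kappa_0$ preserves $P_0 \cap \cT$, and $z$ is an eigenvector of $\kappa_0$ with rational eigenvalue;
\item $\kappa_1$ is multiplication by a rational number.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the restriction and Gysin maps
\[
r : \rH^*(W) \to \rH^*(C,\scR), \qquad g : \rH^*(C,\scR) \to \rH^{*+2}(W \times C).
\]
We have $gr(x)=x(L+eF)$. The Leray spectral sequences degenerate and $\rH^2(C,\scH)=0$, so weak Lefschetz shows that $g$ is injective in degrees at least $2m+2$.

Put $T^i=\rH^i(W)$ for $i \leq 2m$ and $T^{2m+j}=h^j\rH^{2m-j}(W)$ for $j>0$. By hard Lefschetz for $h$ on $Y_0$, the space $T$ is a complement to $\ker L$, and it restricts isomorphically onto the constant part of $\bigoplus \scR^i$.

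For $x \in T^i$ write $hx=\eta(x)+x'$ with $\eta(x) \in T^{i+2}$ and $Lx'=0$. If $i<2m$ then $x'=0$, and we put $\kappa'(x)=0$. If $i \geq 2m$ then $x'=Ly$ for a unique $y \in T^i$, and we put $\kappa'(x)=ey$. Both $r(x')$ and $F\,r(ey)$ have image $eFx'$ under $g$. So in all cases
\begin{equation}
\label{eqn:h-ambient}
h\,r(x)=r(\eta(x))+F\,r(\kappa'(x)).
\end{equation}

We have $T^{2m}=P_0 \oplus hT^{2m-2}$. For $x \in P_0$ write $\kappa'(x)=\kappa_0(x)+hx''$ accordingly, and put $\phi(x)=r(x)-F\,r(x'')$. Since $\eta(x)=0$, we get $h\phi(x)=F\phi(\kappa_0x)$. The operators $\kappa'$ and $\kappa_0$ are defined from the $\Q_\ell[H,h]$-module structure alone, so they preserve the $\Q$-form and its summand $\cT$. Also $Lz=e_2hz$, and $h^2z=0$ in $\rH^*(W)$, as one sees by pushing forward to $Y \times \bP$. Hence $z \in P_0$ and $\kappa_0(z)=(e/e_2)z$. This proves (1).

On $\scH$, start with any $\phi$ inducing the inclusion. Then $h\phi$ lies in $\rH^{2m+2}(C,\scH^\vee \otimes \scR)$, whose Leray filtration has graded pieces
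\[
0, \qquad \rH^1(C,\scH^\vee) \otimes \scR^{2m+1}, \qquad \rH^2(C,\scH^\vee \otimes \scH)=\Q_\ell \cdot F\phi.
\]
As $h : \scR^{2m-1} \to \scR^{2m+1}$ is bijective, we can correct $\phi$ by an element of $\rH^1(C,\scH^\vee)\cdot r(T^{2m-1})$ so that $h\phi=\kappa_1F\phi$ with $\kappa_1 \in \Q_\ell$.

Now $r$ and $\phi$ identify $\scR$ with $T \oplus \scH[-2m]$. By~\eqref{eqn:h-ambient}, the trace of $h : \scR \to \scR[2]$ in $\rH^2(C)=\Q_\ell$ is
\[
N\kappa_1+\sum_i(-1)^i\tr(\kappa'|T^i).
\]
It remains to see that this trace is rational. Since $\scK$ is ULA, the coevaluation and evaluation of $\scR$ are obtained by pushing forward maps
\[
\Delta_*\Q_\ell \to \scK \boxtimes_C \mathbb{D}_{\cY/C}\scK \to \Delta_*\pi^!\Q_\ell
\]
on $\cY \times_C \cY$, where $\Delta$ is the diagonal; see~\cite[\S\S 1--2]{lz}. Their composite is a class $\gamma \in \rH^0(\cY,\pi^!\Q_\ell)=\rH_2^{\mathrm{BM}}(\cY)$, and our trace is the degree of $h \cap \gamma$. Where $\pi$ is smooth, $\gamma$ is the self-intersection $c_{2m}(T_{\cY/C})$ of the diagonal. Restriction of $\rH_2^{\mathrm{BM}}$ to the complement of a finite set is injective. So $\gamma$ is the class of an algebraic $1$-cycle, which proves (2).
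\end{proof}

\subsection{Fibre powers}

Let $k$ be a positive even integer and put $M=mk$. Let $\cY_k$ be the $k$-fold fibre power of $\cY$ over $C$, of dimension $2M+1$, and let $\scK_k$ be the external power of $\scK$ over $C$. This complex is ULA over $C$. It is therefore, up to shift, the intermediate extension of its restriction to the union of the smooth fibres, that is, the intersection complex of $\cY_k$. Its direct image on $C$ is $\scR^{\otimes k}$.

Consider the morphism $f_k : \cY_k \to \bT=\bP^k \times C$. For $I=(i_1,\dots,i_k) \in \{1,2\}^k$, its scheme-theoretic fibre over $o_I=(p_{i_1},\dots,p_{i_k},c_0)$ is
\[
\cZ_I=\Sigma_{i_1} \times \cdots \times \Sigma_{i_k}.
\]
This is a smooth variety of dimension $M$ in the smooth locus of $\cY_k$. Its normal bundle $N_I$ has rank $M+1$. Since $k$ is even, \eqref{eqn:sigma} gives
\[
n_I:=\deg c_M(N_I)=\prod_j\sigma_{i_j}^2>0.
\]

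Embed $\overline{\Q}_\ell$ in $\C$. Fix an integer $\beta$ larger than the genus of $C$ and larger than twice the modulus of every eigenvalue of $\kappa$. Let $h_j$ be the class $h$ on the $j$-th factor, and put
\[
\cL=2(h_1+\dots+h_k+\beta kF).
\]
Let $\kappa^{(k)}$ be the sum of the $k$ copies of $\kappa$ acting on $\scP^{\otimes k}$, and let $\Av$ be the projection of $\scP_{c_0}^{\otimes k}$ onto its monodromy invariants. Set $\sigma_I=\sigma_{i_1} \otimes \cdots \otimes \sigma_{i_k}$.

The Gysin image of $\sigma_I$ in $\rH^2(C,\scP^{\otimes k})$ is $F \cdot \Av\sigma_I$. So by Lemma~\ref{lem:lift} the class
\[
\alpha_I=\tfrac12\,\phi^{\otimes k}\bigl((\beta k+\kappa^{(k)})^{-1}\Av\sigma_I\bigr) \in \rH^{2M}(\cY_k,\scK_k)
\]
satisfies $\cL\alpha_I=[\cZ_I]$. The numbers
\begin{equation}
\label{eqn:aIJ}
a_{IJ}=\alpha_I \cdot \cZ_J=\tfrac12\bigl\langle(\beta k+\kappa^{(k)})^{-1}\Av\sigma_I,\ \sigma_J\bigr\rangle
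\end{equation}
form a symmetric matrix, since $a_{IJ}=\langle\alpha_I,\cL\alpha_J\rangle$.

These numbers are rational. To see this, decompose each tensor factor as $P_0 \oplus \rH_{\mathrm{van}}$. The factors $P_0$ contribute rational numbers by Lemma~\ref{lem:lift}. On the other factors, $\Av$ is the Reynolds operator of $\mathrm{O}_N$ or $\mathrm{SO}_N$, applied to tensors made from two vectors. By classical invariant theory, their contribution is a polynomial over $\Q$ in the inner products of these vectors, and those are rational by~\S\ref{ss:contract}.

\begin{lem}
\label{lem:crude}
For all real numbers $x_I$ we have $\sum a_{IJ}x_Ix_J \leq \sum n_Ix_I^2$.
\end{lem}

\begin{proof}
Blow up the points $o_I$ and their preimages. We get $\tilde f : \widetilde\cY \to \widetilde\bT$. Denote by $\widetilde\scK$ the pullback of $\scK_k$, and by $E_I$ the exceptional divisors on both sides.

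We first check that the pure complex $\tilde f_*\widetilde\scK[2M+1]$ is perverse. Over the open subset of $C$ where the fibres are smooth, $f_k$ is fibrewise a product of semismall maps, hence semismall. Stratify $E_I \subset \widetilde\cY$ by the set of $j$ for which a normal vector has zero image in the tangent space of the $j$-th factor $\bP$. By Lemma~\ref{lem:contract}, a stratum with $l$ such indices has codimension at least $lm$, and its fibres have dimension at most $lm$. So $\tilde f$ is semismall over this open subset. Near the remaining points of $C$ the direct image is ULA, and perversity follows from the t-exactness of nearby cycles.

The ideal of the set of all $o_I$ is generated by sections of a line bundle of class $\cL$, so $\cL-\sum E_I$ is nef on $\widetilde\bT$. The same is then true if the sum runs over any subset of the indices. Hence $\cL-\sum t_IE_I$ is ample whenever $0<t_I<1$ for all $I$.

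We claim that for rational $t_I$ in this range the matrix $\mathrm{diag}(n_I/t_I)-(a_{IJ})$ is invertible. Otherwise let $(x_I)$ be a nonzero rational vector in its kernel, and put $\alpha=\sum x_I\alpha_I$. Then
\begin{equation}
\label{eqn:kernel}
\cL\alpha=\sum x_I[\cZ_I], \qquad t_I\,(\alpha \cdot \cZ_I)=x_In_I.
\end{equation}
Let $\iota_I : E_I \to \widetilde\cY$ be the inclusion, and put $\xi_I=-E_I|_{E_I}$ and $Q_I=N_I/\scO(-1)$. Write $c_M(Q_I)=c_M(N_I)+\xi_I\gamma_I$. By~\cite[Proposition~6.7]{fulton}, the pullback of $[\cZ_I]$ is $\iota_{I*}c_M(Q_I)$. Consider
\[
\tilde\alpha=\alpha-\sum_I\frac{x_I}{t_I}\,\iota_{I*}\gamma_I \in \rH^{2M}(\widetilde\cY,\widetilde\scK).
\]
As $\cL$ is trivial on each $E_I$, we find
\[
\Bigl(\cL-\sum t_IE_I\Bigr)\tilde\alpha=\sum_I\iota_{I*}\bigl(x_Ic_M(N_I)-t_I\,\alpha|_{\cZ_I}\bigr).
\]
Each term vanishes by~\eqref{eqn:kernel}, because $\cZ_I$ is connected of dimension $M$. On the other hand $\xi_Ic_M(Q_I)=-c_{M+1}(N_I)=0$, so
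\[
\deg\bigl(\tilde\alpha|_{E_I}\cdot c_M(Q_I)\bigr)=\alpha \cdot \cZ_I=x_In_I/t_I.
\]
Thus $\tilde\alpha \neq 0$. This contradicts (HL) and proves the claim.

Now fix rational numbers $y_I>n_I$. Start from a much larger rational vector $y'$, for which $\mathrm{diag}(y')-(a_{IJ})$ is positive definite, and lower its coordinates to the $y_I$ one at a time. On each segment the determinant is an affine function with rational coefficients, nonzero at the starting point. A zero would be rational, which the claim excludes. So the matrix stays positive definite. Letting $y_I \to n_I$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sign}}

Let $m_j$ be the $j$-th moment of a coordinate on the unit sphere of $\R^N$. It vanishes for odd $j$. For even $j$ it is positive and decreasing, and $m_j^{1/j} \to 1$. We have
\[
\langle\Av v^{\otimes j},v^{\otimes j}\rangle=m_j\,(v^2)^j,
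\]
since this polynomial identity can be checked over $\R$ by integrating over the compact orthogonal group.

Apply Lemma~\ref{lem:crude} to $x_I=\prod_j\lambda_{i_j}$, for which $\sum x_I\sigma_I=(u+v)^{\otimes k}$. Let $\kappa_z$ be the eigenvalue of $\kappa_0$ on $z$. By~\eqref{eqn:aIJ} and~\eqref{eqn:sigma} we get
\[
\frac12\sum_{j \text{ even}}\binom kj\frac{m_j\,(u^2)^{k-j}(v^2)^j}{\beta k+(k-j)\kappa_z+j\kappa_1} \leq (u^2+v^2)^k.
\]
All terms on the left are nonnegative, and the denominators lie between $0$ and $2\beta k$. Hence
\[
\frac{m_k}{8\beta k}\bigl(|u^2|+|v^2|\bigr)^k \leq (u^2+v^2)^k.
\]
Taking $k$-th roots and letting $k \to \infty$ gives $|u^2|+|v^2| \leq |u^2+v^2|$. So $u^2$ is zero or has the sign of $u^2+v^2=\sum\lambda_i^2\sigma_i^2$, which is $(-1)^m$ by~\eqref{eqn:sigma}. The theorem now follows from~\eqref{eqn:u}.

\section{Application to cup products}

\subsection{Statement}

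We return to an arbitrary algebraically closed field $\F$. The following theorem is proved in~\S\S\ref{ss:degree2}--\ref{ss:degree3}.

\begin{thm}
\label{thm:main}
Let $X$ be a smooth projective variety with $n=b_1(X)>0$.
\begin{enumerate}
\item If $X$ is $2$-semistable, then $\rho_2(X) \geq 1+\frac12(n+1)(\sqrt{4n+9}-3)$.
\item If $X$ is $3$-semistable and its Albanese morphism is finite, then
\[
\rho_3(X) \geq \frac{n^4(n+1)^2}{19(n+2)^4} \geq \frac{n^2}{45}.
\]
\end{enumerate}
\end{thm}

\begin{rmk}
The cup product factors through the cohomology of the maximal pro-$\ell$ quotient of $\pi_1(X)$. So the bound in (1) is also a lower bound for the number of relations of this pro-$\ell$ group.
\end{rmk}

By Remark~\ref{rmk:semistable} we may assume that $X$ has dimension $d$, with $d=2$ in case (1) and $d=3$ in case (2).

\subsection{Real models}

Let $(V,\psi)$ be any symplectic space of dimension $n$, and let $\omega_4$ and $\omega_6$ be alternating forms on $V$ of degrees $4$ and $6$. Through the map $U \mapsto \hat U$ of~\S\ref{ss:operators} we view them as symmetric bilinear and trilinear forms on $\End(V)$. Define $G(U)$, $M(U,U')$ and $K(U,U')$ in $\End(V)$ by
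\begin{gather*}
\tr\bigl(U'G(U)\bigr)=\tr U\tr U'-\omega_4(U,U'), \qquad \tr\bigl(U''M(U,U')\bigr)=\omega_6(U,U',U''),\\
K(U,U')=G(U)G(U')-M(U,U').
\end{gather*}
The operators $G(U)$ and $M(U,U')$ are $\psi$-self-adjoint. By the antisymmetry of $\omega_4$, the trace of the endomorphism $G$ of $\End(V)$ is
\begin{equation}
\label{eqn:trG}
\tr G=n+\omega_4(1,1).
\end{equation}

Over $\C$, choose an antilinear map $J$ on $V$ with $J^2=-1$ such that $\psi(b,Jc)$ is a positive definite Hermitian form. A tensor of even degree is called \emph{real} if it is fixed by $J$. On real tensors of degree $2j$ the form $\psi^{\otimes 2j}$ is positive definite. Let $\cJ$ be the Euclidean space of real $\psi$-self-adjoint operators, with inner product $\tr(UU')$. These operators are Hermitian. Let $\cJ_0 \subset \cJ$ be the traceless part. We regard $K$ as the operator on $V \otimes \cJ_0$ with blocks $K(U_j,U_k)$, where $(U_j)$ is an orthonormal basis of $\cJ_0$. If $\omega_4$ and $\omega_6$ are real, then $G$ and $K$ are Hermitian.

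\begin{prop}
\label{prop:model}
Under the hypotheses of Theorem~\ref{thm:main}, there are a real form $\omega_4$, and for $d=3$ a real form $\omega_6$, such that:
\begin{enumerate}
\item $G$ is positive semidefinite and $G(1)=0$;
\item the bilinear form defined by $\omega_{2d}$ on $\bigwedge^dV$ has rank at most $\rho_d(X)$;
\item for $d=3$, we have $\omega_6(1,-,-)=n\,\omega_4$, and $K$ is positive semidefinite.
\end{enumerate}
\end{prop}

\begin{proof}
Extend scalars along an embedding $\Q_\ell \to \C$. Take $\theta$ from the sequence in Lemma~\ref{lem:balanced}. If $d=3$ put $H=a^*\theta$, which is ample. If $d=2$, let $H$ be an ample $\Q$-class so close to $a^*\theta$ that the second limit in that lemma still holds. Let $\omega_4$ and $\omega_6$ be given by integrating the product of four classes against $H^{d-2}$, and the product of six classes. Put $\mathbf{x}=\omega_4$ if $d=2$, and $\mathbf{x}=(U_\theta,\omega_4,\omega_6)$ if $d=3$. Condition (2) holds, and for $d=3$ we have
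\begin{equation}
\label{eqn:contract-theta}
\tr U_\theta=1, \qquad \omega_6(U_\theta,-,-)=\omega_4.
\end{equation}
Choose smooth sections $X_j \subset X$ of dimension $j \leq d$ by multiples of $H$.

\emph{Step 1: reality.} Identify $V^*$ with $V$ by $\psi$. Since $\psi^{-1}$ is algebraic, every tensor $t \in V^{\otimes 2j}$ obtained from $\mathbf{x}$ and $\psi$ by products, permutations, contractions and $\Q$-linear combinations is an algebraic class on $X^{2j}$. Its restriction to $X_1^{2j}$ is primitive, with square a positive multiple of $(-1)^j\psi^{\otimes 2j}(t,t)$. So Theorem~\ref{thm:sign} shows that $\psi^{\otimes 2j}(t,t)$ is a nonnegative rational number.

We now apply the theorem of Procesi--Schwarz~\cite{ps}. Let a compact group act orthogonally on a Euclidean space, and let $f_1,\dots,f_r$ generate the invariant polynomials. The theorem says that a real point of the variety of relations among the $f_i$ comes from a real vector if and only if the matrix of invariants $\langle\nabla f_i,\nabla f_j\rangle$ is positive semidefinite at that point.

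For the compact symplectic group we can take the $f_i$ to be complete contractions. Their values at $\mathbf{x}$ are rational, and rational combinations of their gradients at $\mathbf{x}$ are tuples of tensors $t$ as above. Hence there is a real point $\mathbf{x}'$ with the same invariants as $\mathbf{x}$. The $\mathrm{Sp}(V)$-orbit of a real point is closed~\cite{birkes}, so $\mathbf{x}'$ lies in the closure of the orbit of $\mathbf{x}$. In particular $\mathbf{x}'$ satisfies (2) and~\eqref{eqn:contract-theta}.

\emph{Step 2: semidefiniteness.} For the original point $\mathbf{x}$, the class $c(U)=a^*\hat U-\tr(U)H$ is primitive, and
\[
\textstyle\int c(U)c(U')H^{d-2}=-\tr\bigl(U\,G(U')\bigr).
\]
If $d=3$ and $U$ is self-adjoint and traceless, put $c(b \otimes U)=b\cdot a^*\hat U+(G(U)b)\cdot H$. This class is orthogonal to $V \cdot H$, hence primitive, and
\[
\textstyle\int c(b \otimes U)\,c(b' \otimes U')=-\psi\bigl(b,K(U,U')b'\bigr).
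\]
Let $(S,j)$ be $(G,2)$ or $(K,3)$, and let $f \in \Q[t]$. View $c \circ f(S)$ as a class in $\rH^j(X) \otimes V^{\otimes j}$. It is algebraic, and its restriction to $X_j \times X_1^j$ is primitive. Its square there is $\tr(Sf(S)^2)$ times a nonzero rational number independent of $f$.

By Theorem~\ref{thm:sign}, the numbers $\tr(Sf(S)^2)$ are therefore all nonnegative or all nonpositive. They are invariants, so the same is true at $\mathbf{x}'$, where $S$ is Hermitian. Thus $G$ and $K$ are semidefinite at $\mathbf{x}'$.

\emph{Step 3: passage to the limit.} We now work with the points $\mathbf{x}'$ along the sequence. We have $\omega_4(1,1) \to n^2$. By~\eqref{eqn:trG}, $G$ is eventually positive semidefinite and stays bounded, so $\omega_4$ is bounded. Also $\tr G(1)=n^2-\omega_4(1,1) \to 0$.

Suppose $d=3$. Then $\epsilon=\|nU_\theta-1\| \to 0$. By~\eqref{eqn:contract-theta} we have $|\tr K|=O(1+\epsilon\|\omega_6\|)$. Since $\cJ=\R U_\theta \oplus \cJ_0$, the same equations give $\|\omega_6\|=O(1+\|K\|)$. As $K$ is semidefinite, $\|K\| \leq |\tr K|$. It follows that $\omega_6$ is bounded.

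A limit point of the $\mathbf{x}'$ has the required properties. The sign of $K$ in (3) is fixed by the formula
\begin{equation}
\label{eqn:trK}
\tr K(U,U')=\tr\bigl(G(U)G(U')\bigr)+n\tr\bigl(U\,G(U')\bigr) \qquad (U,U' \in \cJ_0),
\end{equation}
which holds in the limit.
\end{proof}

\subsection{Products of two classes}
\label{ss:degree2}

Fix forms as in Proposition~\ref{prop:model}. Diagonalizing $G$, we find pairwise orthogonal $B_1,\dots,B_r \in \cJ_0$ with
\[
G(U)=\sum_i\tr(B_iU)B_i, \qquad \mu_i:=\tr(B_i^2)>0.
\]
Put $s_j=\sum_i\mu_i^j$. By~\eqref{eqn:trG} we have $s_1=n(n+1)$. The definition of $G$ reads
\[
\omega_4(c,b,c',b')=\psi(c,b)\psi(c',b')-\sum_i\psi(c,B_ib)\psi(c',B_ib').
\]
This expression changes sign when $b$ and $b'$ are exchanged. In terms of operators, this says that
\begin{equation}
\label{eqn:crossing}
\Phi(U):=\sum_iB_iUB_i=U+\tr(U)\cdot 1-G(U) \qquad\text{for all } U \in \End(V).
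\end{equation}
So $\Phi$ has eigenvalue $n+1$ on the identity, $1-\mu_i$ on $B_i$, and $1$ on the orthogonal complement of these vectors. Computing the trace of $\Phi^3$ in two ways gives
\begin{equation}
\label{eqn:krein}
\sum_{i,j,k}|\tr(B_iB_jB_k)|^2=ns_1+3s_2-s_3.
\end{equation}

Let $\mu=s_2/s_1$. By Cauchy--Schwarz, $s_3 \geq \mu^2s_1$ and $r \geq s_1/\mu$. The left-hand side of~\eqref{eqn:krein} is nonnegative, so $\mu^2-3\mu \leq n$. Therefore
\[
r \geq \frac{2n(n+1)}{3+\sqrt{4n+9}}=\tfrac12(n+1)\bigl(\sqrt{4n+9}-3\bigr).
\]
The form $\omega_4$ has rank $r+1$ on $\bigwedge^2V$, since the $B_i$ are orthogonal to the identity. For $d=2$ this proves Theorem~\ref{thm:main}(1).

\subsection{Products of three classes}
\label{ss:degree3}

Now let $d=3$, and keep the notation of~\S\ref{ss:degree2}. Put $\nu=n+2$ and $w_i=\sqrt{\mu_i}$. Below, $\|\cdot\|$ is the Hilbert--Schmidt norm. The map $\Phi$ preserves positivity and $\Phi(1)=\sum B_i^2=n+1$, so its eigenvalues have modulus at most $n+1$. Hence $\mu_i \leq \nu$.

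Put $U_i=B_i/\mu_i$, $C_{ijk}=\omega_6(U_i,U_j,U_k)$ and $K_{jk}=K(U_j,U_k)$. The real numbers $C_{ijk}$ are symmetric in the three indices. If $U \in \cJ_0$ and $G(U)=0$, then~\eqref{eqn:trK} and the positivity of $K$ force $K(U,-)=0$ on $\cJ_0$, and so $M(U,-)=0$ there. Pairing with $1$, with such $U$, and with the $U_i$, we obtain
\[
M(U_j,U_k)=-\delta_{jk}+\sum_iC_{ijk}B_i, \qquad K_{jk}=\delta_{jk}+B_jB_k-\sum_iC_{ijk}B_i.
\]
The block matrix $(K_{jk})$ is positive semidefinite. Therefore so is the operator
\[
\Xi=\sum_{j,k}w_jw_k\,K_{jk} \otimes K_{jk}
\]
on $V \otimes V$, which is a compression of its tensor square. Its trace is
\begin{equation}
\label{eqn:trXi}
\sum_{j,k}w_jw_k(\tr K_{jk})^2=\sum_j\mu_j(n+\mu_j)^2 \leq 4\nu^4.
\end{equation}
We use the positivity of $\Xi$ twice.

First, the trace of $\Xi$ composed with the flip of $V \otimes V$ is at most $\tr\Xi$. Thus $\sum w_jw_k\tr(K_{jk}^2) \leq 4\nu^4$. We have
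\[
\|K_{jk}\|^2-\operatorname{Re}\tr(K_{jk}^2)=\tfrac12\|B_jB_k-B_kB_j\|^2 \leq 2\|B_jB_k\|^2,
\]
and $\sum w_jw_k\|B_jB_k\|^2=\tr\bigl((\sum w_jB_j^2)^2\bigr) \leq \nu\,n(n+1)^2 \leq \nu^4$. Hence
\begin{equation}
\label{eqn:normK}
\sum_{j,k}w_jw_k\|K_{jk}\|^2 \leq 6\nu^4.
\end{equation}

Second, identify $V \otimes V$ unitarily with $\End(V)$ by means of $\psi$. The $\psi$-adjoint of $K_{jk}$ is $K_{kj}=K_{jk}^*$, so $\Xi$ becomes $U \mapsto \sum w_jw_kK_{jk}UK_{jk}^*$. By~\eqref{eqn:crossing},
\begin{align*}
0 \leq \sum_i\tr\bigl(B_i\,\Xi(B_i)\bigr)&=\sum_{j,k}w_jw_k\tr\bigl(\Phi(K_{jk})K_{jk}^*\bigr)\\
&=\sum_{j,k}w_jw_k\Bigl(\|K_{jk}\|^2+(\tr K_{jk})^2-\sum_i|\tr(B_iK_{jk})|^2\Bigr).
\end{align*}
With~\eqref{eqn:trXi} and~\eqref{eqn:normK} this gives
\[
\sum_{i,j,k}w_jw_k\,\bigl|\tr(B_iB_jB_k)-\mu_iC_{ijk}\bigr|^2 \leq 10\nu^4.
\]
Since $3\mu_i-\mu_i^2 \leq 9/4$, the right-hand side of~\eqref{eqn:krein} is at most $(n+9/4)s_1 \leq \nu^3$. So $\sum w_jw_k|\tr(B_iB_jB_k)|^2 \leq \nu^4$, and the triangle inequality yields
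\[
\sum_{i,j,k}\mu_i^2w_jw_k\,C_{ijk}^2 \leq (1+\sqrt{10})^2\nu^4 \leq 18\nu^4.
\]
The geometric mean of the three cyclic permutations of $\mu_i^2w_jw_k$ is $\mu_i\mu_j\mu_k$. As $C_{ijk}$ is symmetric, we conclude that
\[
\sum_{i,j,k}\mu_i\mu_j\mu_k\,C_{ijk}^2 \leq 18\nu^4.
\]

Finally, consider the Hermitian block matrix $S=\bigl(-w_jw_kM(U_j,U_k)\bigr)$. Its rank is at most $\rho_3(X)$ by Proposition~\ref{prop:model}(2). We have
\[
\tr S=ns_1=n^2(n+1), \qquad \tr(S^2)=ns_2+\sum_{i,j,k}\mu_i\mu_j\mu_k\,C_{ijk}^2 \leq 19\nu^4.
\]
The inequality $\rk S \geq (\tr S)^2/\tr(S^2)$ gives the first bound in Theorem~\ref{thm:main}(2). The second follows because $n \geq 6$.

\section{Optimality}

\subsection{Fano schemes of Hermitian hypersurfaces}

Assume that $\F$ has characteristic $p>0$, and let $Q \geq 3$ be a power of $p$. Equip $\F^{2d+1}$ with the form $\beta(x,y)=\sum x_i^Qy_i$, and let $F_d$ be the scheme of totally isotropic subspaces of dimension $d$. By~\cite[Theorems~A and~B]{cheng1}, $F_d$ is a smooth projective variety of dimension $d$. The curve $F_1$ is the Fermat curve of degree $Q+1$. The formulas of \emph{loc.~cit.} (see also~\cite[Theorem~A]{cheng2}) give
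\begin{gather*}
b_1(F_d)=\frac{Q^{2d+1}-Q}{Q+1},\\
b_2(F_2)=Q^6-Q^5+Q^4-Q^3+Q^2+1, \qquad b_3(F_3)=Q^{12}+O(Q^{11}).
\end{gather*}

\begin{thm}
\label{thm:examples}
For $d \in \{2,3\}$, the variety $F_d$ is $d$-semistable and has finite Albanese morphism. As $Q \to \infty$ we have $b_2(F_2) \sim b_1(F_2)^{3/2}$ and $b_3(F_3) \sim b_1(F_3)^2$.
\end{thm}

The asymptotics are clear from the formulas above. We prove the other assertions in the next two subsections.

\subsection{Finiteness}

Let $\sigma$ be the $Q^2$-th power map on coordinates, and call a subspace \emph{rational} if it is stable under $\sigma$. Put $L^\perp=\{y : \beta(y,L)=0\}$. We have $\beta(x,y)^Q=\beta(y,\sigma x)$.

Let $\Pi,J \in F_d$ with $J$ rational, and put $L=\Pi \cap J$. All isotropic vectors of $J^\perp$ lie in $J$, so $L=\Pi \cap J^\perp$. Moreover $\Pi \subset (L+\sigma L)^\perp$, and $J^\perp$ has codimension $d-\dim(L+\sigma L)$ in this space. Thus $\dim L \geq \dim(L+\sigma L)$, which means that $L$ is rational. Consequently the Pl\"ucker hyperplane section
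\[
D_J=\{\Pi : \Pi \cap J^\perp \neq 0\}
\]
is the union of the subvarieties $F(x)=\{\Pi \supset x\} \cong F_{d-1}$, where $x$ runs over the rational lines in $J$.

Let $I$ be a rational isotropic subspace of dimension $d-1$. On the open set where $\Pi \cap I=0$, the rule $\Pi \mapsto (\Pi \cap I^\perp)+I$ defines a map to the Fermat curve of isotropic lines in $I^\perp/I$. This curve has positive genus, so the map extends to a morphism $\varphi_I$ on $F_d$, which contracts every curve contracted by the Albanese morphism. By continuity $\varphi_I(\Pi) \cap \Pi \neq 0$ for all $\Pi$.

We show by induction on $d$ that no curve $\Gamma$ is contracted by all the $\varphi_I$. The case $d=1$ is trivial. For $d \geq 2$, such a curve meets $D_J$, hence some $F(x)$ with $x \subset J$. Choose a rational $I$ with $J=I \oplus x$. Then $\varphi_I$ maps $F(x)$ to the point $J$, so $\Gamma \subset \varphi_I^{-1}(J) \subset D_J$. Thus $\Gamma$ lies in some $F(x')$.

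Complete $x'$ to a rational hyperbolic plane $x' \oplus y$. For $I'$ in the orthogonal complement of this plane, $\varphi_{y \oplus I'}$ restricts on $F(x') \cong F_{d-1}$ to $\varphi_{I'}$. This contradicts the induction hypothesis. So the Albanese morphism of $F_d$ is finite.

\subsection{Semistability}

The group $\mathrm{SU}_{2d+1}(Q)$ acts on $V=\rH^1(F_d)$. The action is nontrivial, because the stabilizer of $I$ acts nontrivially on the cohomology of the Fermat curve, which has genus at least $2$. By Landazuri--Seitz~\cite{ls}, every nontrivial irreducible complex representation of this group has dimension at least $(Q^{2d+1}-Q)/(Q+1)$. Hence $V$ is absolutely irreducible. If $\theta$ is an invariant ample class on $A$ and $H=a^*\theta$, Schur's lemma gives $U_\theta=1/n$.

Let $A'$ be a quotient of $A$ of dimension $q'$, and let $e$ be the dimension of the image of $F_d$ in $A'$. By Poincar\'e reducibility we can write $\theta=\theta'+\theta''$, where both classes are nef, $\theta'$ comes from $A'$, and $\theta'\theta^{-1}$ is a projector of rank $2q'$. Then $\int a^*\theta'\,H^{d-1}=q'/q$ by~\S\ref{ss:operators}. Since $(a^*\theta')^{e+1}=0$, we obtain
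\[
\frac{dq'}{q}=\sum_{i \leq e}i\binom di\int(a^*\theta')^i(a^*\theta'')^{d-i} \leq e\int H^d=e.
\]
So $F_d$ is $d$-semistable, and Theorem~\ref{thm:examples} is proved.

\end{document}
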